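\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\qker}{\mathcal{Q}ker}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}

\title{Quasimorphisms and Wall's question in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

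\begin{document}

\begin{abstract}
We prove that a $\PD^3$ group with an unbounded quasimorphism whose quasikernel is coarsely connected is the fundamental group of a closed aspherical $3$-manifold, and that this manifold carries a flow along which the quasimorphism grows linearly. This strengthens a theorem of Heim--Thomas, who found a quasiisometric model for such a group. Neither hyperbolicity nor atoroidality is assumed. The proof gives a Nielsen--Thurston decomposition for any finitely generated group with a quasikernel coarsely equivalent to $\HH^2$, and turns it into a proper cocompact action on $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

Stallings \cite{Sta} showed that a closed aspherical $3$-manifold fibres over $S^1$ as soon as its fundamental group maps onto $\Z$ with finitely generated kernel. The manifold need not be given in advance. By work of Hillman \cite[Theorem 1.19]{Hil} and Eckmann, M\"uller and Linnell \cite{EM,EL}, a $\PD^3$ group with such a homomorphism is the fundamental group of a closed aspherical surface bundle over $S^1$; see also \cite{BKK}. For these groups, this answers the question of Wall \cite{Wal} of whether every $\PD^3$ group is a $3$-manifold group.

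Heim and Thomas replaced the homomorphism by a homogeneous quasimorphism $\phi$ of defect $D$, and its kernel by the \emph{quasikernel} $\qker(\phi)=\phi^{-1}([-2D,2D])$. Their main result is the following.

\begin{theorem}[{Heim--Thomas \cite[Theorem A]{HT}}]\label{thm:HT}
Suppose that $\phi$ is a nontrivial homogeneous quasimorphism on a $\PD^3$ group $G$, with coarsely connected quasikernel. Unless $G$ is the group of a torus or Klein-bottle bundle over $S^1$, the quasikernel is coarsely equivalent to $\HH^2$ and $G$ is quasiisometric to a Riemannian metric of bounded geometry on $\R^3$.
\end{theorem}

Their construction does not provide an action of $G$ on $\R^3$, so it leaves Wall's question open for these groups. We settle it, and also find the counterpart of the suspension flow of a fibration. Following Calegari--Zung \cite{CZ}, we say that $\phi$ is \emph{adapted} to a flow if it grows linearly along the lifted flow lines (Definition~\ref{def:adapted}).

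\begin{thmx}\label{thm:A}
Let $G$ be a $\PD^3$ group with a nontrivial homogeneous quasimorphism $\phi$. If $\qker(\phi)$ is coarsely connected, then $G$ is the fundamental group of a closed aspherical $3$-manifold $M$, and $\phi$ is adapted to a continuous flow on $M$. Conversely, if $\phi$ is not a homomorphism and such a manifold and flow exist, then $\qker(\phi)$ is coarsely connected.
\end{thmx}

Geometrisation \cite{MT} and Mostow rigidity give the following consequence.

\begin{corollary}\label{cor:hyp}
A $\PD^3$ group that has no $\Z^2$ subgroup, and has a nontrivial homogeneous quasimorphism with coarsely connected quasikernel, is a cocompact lattice in $\Isom(\HH^3)$.
\end{corollary}

For word-hyperbolic $G$, the existence of $M$ is an instance of the Cannon conjecture. Calegari--Loukidou \cite{CL} prove that conjecture for groups whose boundary carries an invariant CaTherine wheel, and a proof of the whole conjecture has been announced in \cite{OAI}. We use neither result, and neither applies to a group that is not known to be hyperbolic. Theorem~\ref{thm:A} covers groups containing $\Z^2$, and in Corollary~\ref{cor:hyp} hyperbolicity is part of the conclusion. Wall's question for $\PD^3$ groups without such a quasimorphism is not addressed here.

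Poincar\'e duality is needed only to identify the quasikernel. After that we work with an arbitrary finitely generated group, which may have torsion.

\begin{thmx}\label{thm:B}
Let $G$ be a finitely generated group and $\phi\colon G\to\R$ a nontrivial homogeneous quasimorphism such that $\phi^{-1}([-C,C])$ is coarsely equivalent to $\HH^2$ for all large $C$. Then $G$ acts properly discontinuously and cocompactly on $\R^2\times\R$ by homeomorphisms commuting with the translation flow in the last coordinate, and $\phi$ is adapted to this flow.
\end{thmx}

Such a group acts on $S^1=\partial\HH^2$, as in \cite{Cal01,HT}, and therefore on the set of geodesics of $\HH^2$. The main step towards Theorem~\ref{thm:B} is a Nielsen--Thurston decomposition of this action.

\begin{thmx}\label{thm:C}
In the setting of Theorem~\ref{thm:B}, there is a canonical, possibly empty, $G$-invariant locally finite set $\Sigma$ of disjoint geodesics, whose stabilisers are virtually $\Z^2$, with the following property. If $\Omega$ is the closure of a complementary region of $\Sigma$ and $H$ is its stabiliser, then either
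\begin{enumerate}
\item some $z\in H$ with $\phi(z)\neq0$ fixes every ideal point of $\Omega$, or
\item $H$ preserves two transverse minimal laminations of $\Omega$, each of whose gaps is a finite ideal polygon or a crown.
\end{enumerate}
\end{thmx}

Heim--Thomas prove that the circle action is faithful when $G$ is a hyperbolic $\PD^3$ group \cite[Theorem D]{HT}. Our description of the action gives more.

\begin{corollary}\label{cor:faithful}
In the setting of Theorem~\ref{thm:B}, if $G$ is torsion-free and has no infinite cyclic normal subgroup, then it acts faithfully on $S^1$.
\end{corollary}

Theorem~\ref{thm:C} has several precursors in which a $3$-manifold is given from the start. Thurston \cite{Thu} developed such a theory for slitherings, and Fenley \cite{Fen} treated toroidal manifolds with a uniform foliation. The closest is Calegari's preprint \cite{Cal01}, which builds a pair of laminations from a quasimorphism on an atoroidal $3$-manifold group. On closed hyperbolic $3$-manifolds, \cite{CL,CZ} relate these quasimorphisms to pseudo-Anosov flows without perfect fits. In the other direction, Baik--Jung--Kim \cite{BJK} and Barthelm\'e--Fenley--Mann \cite{BFM} recover $3$-manifolds from suitable invariant laminations or bifoliated planes.

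Our treatment of crowns and fixed points, and the collapse of two laminations to a plane, are modelled on Casson--Bleiler \cite{CB}, while case (1) is close in spirit to Rieffel's work on $\HH^2\times\R$ \cite{Rie}. We have neither a surface nor a normal subgroup to work with. What replaces them is the conjugation invariance of $\phi$, which bounds the number of times that a stretched quadruple of points can cross its own translates (Lemma~\ref{lem:count}).

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:susp} reduces Theorem~\ref{thm:B} to finding a suitable action on a plane. We study the circle action in Section~\ref{sec:circle} and construct $\Sigma$ in Section~\ref{sec:closed}. Section~\ref{sec:periodic} deals with regions of the first kind, and Section~\ref{sec:lam} finds the laminations in the others, proving Theorem~\ref{thm:C}. These are turned into surfaces in Section~\ref{sec:plane}. In Section~\ref{sec:final} we glue the surfaces together and prove Theorems~\ref{thm:A} and~\ref{thm:B}.

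\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
$\PD^3$ groups are taken over $\Z$; they are finitely generated and torsion-free. Actions are by homeomorphisms, and need not be faithful or preserve orientation. The setwise stabiliser of $F$ is written $G_F$. We pass to subsequences without changing notation.

We use the disc model of $\HH^2$, with centre $o$, and the Euclidean distance on $S^1$. A tuple is \emph{$\delta$-separated} if its entries are pairwise at least $\delta$ apart. A family of triples is relatively compact in the space of distinct triples exactly when it is $\delta$-separated for some $\delta>0$. The cross-ratio is
\[
[x,y,z,w]=\frac{|x-y|\,|z-w|}{|x-z|\,|y-w|}.
\]

\subsection{Quasimorphisms and quasikernels}\label{sub:qm}
Let $\phi$ be a nontrivial homogeneous quasimorphism of defect $D$ on a finitely generated group $G$ with a left-invariant word metric. We call $\phi(g)$ the \emph{height} of $g$. Height is invariant under conjugation, $D$ is the supremum of the heights of commutators, and $\phi$ is a homomorphism on each amenable subgroup \cite[Chapter 2]{Cal09}.

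The sets $X_C=\phi^{-1}([-C,C])$ are called \emph{slabs}. Fix $c$ with $\phi(c)>0$ and put $C_0=\phi(c)+D$. Each $g$ can be written as $g'c^k$ with $g'\in X_{C_0}$ and $|k|$ bounded in terms of $|\phi(g)|$. So the slabs with $C\geq C_0$ are at finite Hausdorff distance from one another. If $D>0$ we take $c$ to be a commutator, and then $\qker(\phi)$ is one of these slabs. In the same way, if a subgroup meets each slab in a finite set and contains an element $z$ of nonzero height, then $\langle z\rangle$ has finite index in it.

Suppose that $G$ acts properly discontinuously and cocompactly on a locally compact metrisable space $Z$. A partition of unity gives a continuous $\bar\phi\colon Z\to\R$ for which $\bar\phi(gx)-\bar\phi(x)-\phi(g)$ is bounded, and $\bar\phi$ is unique up to a bounded function.

\begin{definition}\label{def:adapted}
Let $\Phi$ be a flow on $Z$ commuting with $G$. We say that $\phi$ is \emph{adapted} to $\Phi$ if there is $K>0$ such that $\bar\phi(\Phi_tx)-\bar\phi(x)\geq t/K-K$ for all $x\in Z$ and $t\geq 0$. For a flow on a closed manifold we apply this to the universal cover.
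\end{definition}

\subsection{Laminations}
We identify a geodesic with its pair of endpoints, and say that two geodesics \emph{cross} if these pairs are disjoint and linked. A \emph{lamination} is a closed set of geodesics, its \emph{leaves}, no two of which cross. A \emph{side} of a closed set $F\subset S^1$ with at least two points is a geodesic joining the ends of a component of $S^1\setminus F$. A \emph{gap} of a lamination is the closure in $\HH^2$ of a complementary region. It is the convex hull of its set of ideal points, or \emph{vertices}, and its sides are leaves. Homeomorphisms of $S^1$ act on all of these objects, though not on points of $\HH^2$.

We will use two finiteness facts freely. For each $\delta>0$, a closed set has only finitely many sides with $\delta$-separated endpoints. Also, only finitely many gaps of a lamination have a $\delta$-separated triple of vertices, because these triples span triangles with disjoint interiors, each containing a disc of fixed radius within a fixed compact set.

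\subsection{Convergence groups and decompositions}
We need three classical theorems.

\begin{theorem}[Bowditch \cite{Bow}]\label{thm:bow}
A group acting properly discontinuously and cocompactly on the distinct triples of a perfect compact metrisable space $Y$ is hyperbolic, and $Y$ is equivariantly homeomorphic to its boundary.
\end{theorem}

\begin{theorem}[Tukia, Gabai, Casson--Jungreis \cite{Tuk,Gab,CJ}]\label{thm:conv}
A discrete convergence group of homeomorphisms of $S^1$ is topologically conjugate to a discrete subgroup of $\Isom(\HH^2)$.
\end{theorem}

\begin{theorem}[Moore \cite{Moo}]\label{thm:moore}
The quotient of $\R^2$ by an upper semicontinuous decomposition into compact, connected, nonseparating sets is homeomorphic to $\R^2$.
\end{theorem}

\section{Suspending an action along a quasimorphism}\label{sec:susp}

In this section we generalise the construction of a mapping torus.

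\begin{definition}
An action of a subgroup $H\leqslant G$ on a nonempty locally compact metrisable space $P$ is \emph{$\phi$-geometric} if the following hold.
\begin{enumerate}
\item[(G1)] For each compact $L\subset P$ and each $C$, only finitely many $h\in H\cap X_C$ satisfy $hL\cap L\neq\emptyset$.
\item[(G2)] There are a compact $L\subset P$ and a constant $C$ such that, for all $p\in P$ and $t\in\R$, some $h\in H$ satisfies $|\phi(h)-t|\leq C$ and $h^{-1}p\in L$.
\end{enumerate}
\end{definition}

Both conditions hold for $H$ if and only if they hold for a subgroup of finite index.

\begin{proposition}\label{prop:susp}
A $\phi$-geometric action of $H$ on $P$ lifts to a properly discontinuous cocompact action on $P\times\R$ that commutes with the translation flow of $\R$, and $\phi|_H$ is adapted to this flow.
\end{proposition}

\begin{proof}
Take $L$ and $C$ as in (G2), and a compactly supported continuous $\rho\colon P\to[0,1]$ equal to $1$ on $L$. For $p\in P$, let $\mu_p$ be the measure on $\R$ to which each $u\in H$ contributes an atom of mass $\rho(u^{-1}p)$ at $\phi(u)$. By (G2), closed intervals of length $2C$ have mass at least $1$. If $u,u'$ contribute nontrivially to the same unit interval, then (G1) confines $u^{-1}u'$ to a fixed finite set, so unit intervals have uniformly bounded mass. Let $m_p(t)$ be the signed mass of the interval from $0$ to $t$. There is then $K$, independent of $p$, such that
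\begin{equation}\label{eq:mass}
(t'-t)/K-K\leq m_p(t')-m_p(t)\leq K(t'-t)+K\qquad\text{for } t\leq t'.
\end{equation}

Let $\chi$ be the indicator function of $\{\phi>0\}$, and for $g,h\in H$ put
\[
\beta_p(g,h)=\sum_{u\in H}\rho(u^{-1}p)\bigl(\chi(u^{-1}h)-\chi(u^{-1}g)\bigr).
\]
Note that $\chi(u^{-1}h)$ is $1$ if $\phi(u)<\phi(h)-D$, and $0$ if $\phi(u)>\phi(h)+D$. By (G1) the sum is therefore finite, locally uniformly in $p$, and so continuous in $p$. Moreover $\beta_p(1,h)-m_p(\phi(h))$ is bounded independently of $p$ and $h$. The identities
\[
\beta_p(g,h)+\beta_p(h,k)=\beta_p(g,k),\qquad \beta_{kp}(kg,kh)=\beta_p(g,h)
\]
show that $h^{-1}(p,t)=(h^{-1}p,\,t-\beta_p(1,h))$ defines an action.

If $h^{-1}$ takes a point of a given compact set back into that set, then $\beta_p(1,h)$ is bounded, and hence so is $\phi(h)$ by \eqref{eq:mass}. By (G1) there are finitely many such $h$, so the action is proper. Given $(p,t)$, use (G2) and \eqref{eq:mass} to find $h$ with $h^{-1}p\in L$ and $m_p(\phi(h))-t$ uniformly bounded. Then $h^{-1}(p,t)$ lies in a fixed compact set, so the action is cocompact. It also follows that $\bar\phi(p,t)-\phi(h)$ is bounded. Thus $m_p(\bar\phi(p,t))-t$ is bounded, and \eqref{eq:mass} shows that $\phi$ is adapted.
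\end{proof}

\section{The action on the circle}\label{sec:circle}

\begin{convention}
Until the proof of Theorem~\ref{thm:A}, the pair $(G,\phi)$ satisfies the hypotheses of Theorem~\ref{thm:B}.
\end{convention}

The action in the next proposition is the one considered in \cite{Cal01} and \cite[Section 9]{HT}.

\begin{proposition}\label{prop:circle}
There is an action of $G$ on $S^1$ with the following properties.
\begin{enumerate}
\item For each $C$ there is a homeomorphism $\eta$ of $[0,\infty)$ such that $[gx,gy,gz,gw]\leq\eta([x,y,z,w])$ for all $g\in X_C$ and all distinct $x,y,z,w$.
\item The action on the space of distinct triples is $\phi$-geometric.
\item There is no finite orbit.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X=X_{C_0}$, and let $\theta\colon X\to\HH^2$ be a coarse equivalence with $\theta(1)=o$ and coarse inverse $\bar\theta$. Extend $\theta$ to $G$ by $\theta(g'c^k)=\theta(g')$, choosing one decomposition as in Subsection~\ref{sub:qm} for each element outside $X$. Then $\theta$ is a coarse equivalence on each large slab. Put $f_g(p)=\theta(g\bar\theta(p))$. Left multiplication by $g$ is an isometry that changes heights by at most $|\phi(g)|+D$. Hence $f_g$ is a coarse equivalence of $\HH^2$, with control depending only on a bound for $|\phi(g)|$, and $f_gf_h$ is at bounded distance from $f_{gh}$. As $\HH^2$ is geodesic, the maps $f_g$ with $g$ in a given slab are uniform quasiisometries. Their boundary maps define the action, and (1) is the usual quasi-M\"obius property of such maps \cite{Pau}.

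Let $\pi(\tau)$ be the centre of the ideal triangle spanned by a triple $\tau$. The map $\pi$ is proper. For $g$ in a given slab, the distances $d(f_g\pi(\tau),\pi(g\tau))$ and $d(f_g(o),\theta(g))$ are uniformly bounded. So if $\tau$ and $g\tau$ lie in a given compact set, $\theta(g)$ lies in a bounded set, which proves (G1). Given $\tau$ and $t$, choose $k$ with $|k\phi(c)-t|\leq\phi(c)$, and $g\in X$ with $\theta(g)$ uniformly close to $\pi(c^{-k}\tau)$. Then $h=c^kg$ satisfies (G2).

Suppose that $a$ has finite orbit. Consider the elements $u\in X$ such that $d(o,\theta(u))\leq R$ and the ray from $\theta(u)$ to $a$ passes within distance $1$ of $o$. The second condition holds on a half-plane, so their number grows exponentially in $R$. Applying $f_{u^{-1}}$ and the Morse lemma, we see that $\theta(u^{-1})$ lies uniformly close to the ray from $o$ to $u^{-1}a$, at distance $O(R)$ from $o$. There are finitely many such rays, so only $O(R)$ elements $u^{-1}\in X$ can do this. This contradiction proves (3).
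\end{proof}

We will mostly use (1) in the following form. If the heights of the $v_n$ are bounded and $[x_n,y_n,z_n,w_n]\to0$, then
\begin{equation}\label{eq:zoom}
|v_nx_n-v_ny_n|\cdot|v_nz_n-v_nw_n|\to0.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:faithful}]
By (G1), the kernel of the action meets each slab in a finite set. If it is nontrivial, then it is infinite and so contains an element of nonzero height. It is then torsion-free and virtually cyclic, hence infinite cyclic.
\end{proof}

\begin{definition}
A closed set $F\subset S^1$ with at least two points is \emph{null} if, for each $\delta>0$, only finitely many of its $G$-translates have diameter at least $\delta$. A \emph{closed geodesic} is a geodesic whose pair of endpoints is null, that is, a geodesic with locally finite orbit.
\end{definition}

When $\phi$ comes from a surface bundle, the latter are the lifts of the closed geodesics of the fibre that are periodic under the monodromy. Note that $S^1$ itself is null.

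\begin{lemma}\label{lem:inherit}
Let $F$ be null. There are $\delta,C>0$ such that, for each triple $\tau$ with at least two entries in $F$ and each $t\in\R$, some $v\in G_F$ has $|\phi(v)-t|\leq C$ and makes $v^{-1}\tau$ $\delta$-separated. Similarly, if a triple has only finitely many $\delta$-separated translates for each $\delta$, then its stabiliser contains an element of nonzero height.
\end{lemma}

\begin{proof}
Choose $u\in G$ for $\tau$ and $t$ by (G2). The diameter of $u^{-1}F$ is bounded below, so $u^{-1}F=u_i^{-1}F$ for one of finitely many fixed elements $u_i$. Take $v=uu_i^{-1}$. For the second claim, use the triple in place of $F$ and let $t$ be large.
\end{proof}

\begin{lemma}\label{lem:asymp}
Let $\ell\neq\ell'$ be geodesics with a common endpoint, and suppose that both endpoints of $\ell$ lie in a null set $F$. There are $v_n\in G_F$ such that $v_n\ell$ and $v_n\ell'$ converge to the same geodesic.
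\end{lemma}

\begin{proof}
Write $\ell=\{a,b\}$ and $\ell'=\{a',b\}$, and let $x_n\to b$ with $x_n\neq b$. Choose $v_n\in G_F$ of bounded height such that $v_n(a,b,x_n)$ converges to a distinct triple. As $[b,x_n,a,a']\to0$, \eqref{eq:zoom} gives $|v_na-v_na'|\to0$.
\end{proof}

The next lemma is our source of closed geodesics. We write $F'$ for the set of accumulation points of $F$.

\begin{lemma}\label{lem:derived}
Let $F\subset S^1$ be closed and infinite. Suppose that, for each $\delta$, only finitely many translates of $F$ contain a $\delta$-separated triple. Then $F'$ has at least two points, and its sides are closed geodesics.
\end{lemma}

\begin{proof}
Take $x\in F'$, points $x_n\in F\setminus\{x\}$ tending to $x$, and distinct $y,y'\in F\setminus\{x\}$. Choose $v_n$ of bounded height such that $v_n(x,x_n,y)$ converges to a distinct triple. We may assume that $v_nF$ is a fixed translate $F_0$. By \eqref{eq:zoom}, the distinct points $v_ny$ and $v_ny'$ have the same limit. This limit and that of $v_nx$ are two different points of $F_0'$.

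It now suffices to show that $F'$ is null. If not, there are distinct translates $g_nF'$ of diameter at least some $\delta>0$. The sets $g_nF$ are distinct, so by hypothesis we may assume that they converge to a two-point set $\{a,b\}$. Write $g_nF=A_n\sqcup B_n$ with $A_n\to\{a\}$ and $B_n\to\{b\}$. Both parts meet $g_nF'$, so both are infinite. Let $x_n,y_n$ be the extreme points of $A_n$, and let $z_n\in B_n$. Choose $v_n$ of bounded height with $v_n(x_n,y_n,z_n)$ converging to a distinct triple $(x,y,z)$. Again we may assume that $v_ng_nF$ is a fixed set $F_0$. The sets $v_nA_n$ avoid a fixed neighbourhood $W$ of $z$, whereas $v_nB_n\to\{z\}$ by \eqref{eq:zoom}. So $v_nB_n=F_0\cap W$ for large $n$. This is a fixed infinite set of diameter zero, which is absurd.
\end{proof}

\section{Closed geodesics and the canonical decomposition}\label{sec:closed}

For a closed geodesic $\alpha$, let $S_\alpha$ be the finite-index normal subgroup of $G_\alpha$ that preserves each endpoint of $\alpha$ and each of the two open arcs between them.

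\begin{lemma}\label{lem:Z2}
Let $A$ be either of these arcs.
\begin{enumerate}
\item The action of $S_\alpha$ on $A$ is $\phi$-geometric.
\item The torsion elements of $S_\alpha$ form a finite normal subgroup that acts trivially on $A$, with quotient $\Z^2$. The restriction of $\phi$ to $S_\alpha$ is a nonzero homomorphism.
\item Some element of $S_\alpha$ has no fixed point in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:circle}(2) and Lemma~\ref{lem:inherit}, applied to triples made of the endpoints of $\alpha$ and a point of $A$. Proposition~\ref{prop:susp} then gives a proper, cocompact, orientation-preserving action on $A\times\R$. An element of finite order acts trivially on $A$, and so also on each line $\{p\}\times\R$. Thus the quotient of $S_\alpha$ by a finite subgroup is the fundamental group of a closed orientable surface. This surface has a flow without fixed points, so it is a torus. Hence $\phi$ is a homomorphism on $S_\alpha$, and it is nonzero by (G2).

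Large slabs in $\Z^2$ are infinite, so by (G1) no point of $A$ is fixed by all of $S_\alpha$. Two commuting increasing homeomorphisms of a line that both have fixed points have a common one. So one of the two generators of $\Z^2$ has no fixed point.
\end{proof}

By (3), $A$ is a component of $S^1\setminus\Fix(s)$ for some $s\in G$, so there are only countably many closed geodesics. By Lemma~\ref{lem:asymp}, distinct closed geodesics have no common endpoint.

\begin{definition}
Let $\Sigma$ be the set of closed geodesics that cross no closed geodesic. A \emph{piece} is the closure of a component of $\HH^2\setminus\bigcup\Sigma$. The members of $\Sigma$ contained in a piece are its \emph{boundary leaves}. If $\Sigma$ is empty, the only piece is $\HH^2$.
\end{definition}

\begin{proposition}\label{prop:sigma}
The set $\Sigma$ is locally finite, and there are finitely many orbits of members of $\Sigma$ and of pieces. The set of ideal points of a piece is null and perfect, and its stabiliser is finitely generated.
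\end{proposition}

\begin{proof}
The closure $\overline\Sigma$ is a lamination. Suppose that $\alpha_n\in\Sigma\setminus\{\alpha\}$ converge to $\alpha\in\Sigma$. We may assume that their endpoints all lie in one open arc $A$ bounded by $\alpha$. If $s\in S_\alpha$ has no fixed point in $A$, then $s\alpha_n$ crosses $\alpha_n$ for large $n$, which is impossible. So each $\alpha\in\Sigma$ is isolated in $\overline\Sigma$, and is therefore a side of a gap.

Apply (G2) to the endpoints of $\alpha$ and a third vertex of this gap. This moves the gap to one of finitely many gaps, and $\alpha$ to one of finitely many of their sides. So $\Sigma$ is a finite union of orbits, each of which is locally finite. It follows that only finitely many pieces meet any compact set. Hence their ideal sets are null, and by (G2) they form finitely many orbits. An isolated ideal point would be a common endpoint of two closed geodesics.

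Finally, $G$ acts cocompactly on the tree dual to $\Sigma$ with finitely generated edge stabilisers. As $G$ is finitely generated, so are the vertex stabilisers, by Bass--Serre theory.
\end{proof}

\begin{convention}
In Sections~\ref{sec:periodic}--\ref{sec:plane} we fix a piece $\Omega$, with set of ideal points $Y$ and stabiliser $H$.
\end{convention}

Our aim in these sections is to construct the following object.

\begin{definition}\label{def:model}
A \emph{model} for $\Omega$ is a simply connected noncompact surface with a $\phi$-geometric action of $H$, whose boundary components $\partial_\alpha$ are indexed equivariantly by the boundary leaves $\alpha$ of $\Omega$. We require each $\partial_\alpha$ to carry a metric isometric to $\R$, these metrics to be preserved by $H$, and $S_\alpha$ to act on $\partial_\alpha$ by translations.
\end{definition}

\section{Periodic pieces}\label{sec:periodic}

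We call $\Omega$ \emph{periodic} if some $z\in H$ of nonzero height acts trivially on $Y$.

\begin{proposition}\label{prop:periodic}
A periodic piece has a model.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of the action of $H$ on $Y$, and let $\Gamma=H/N$. By (G1), $N$ meets each slab in a finite set. Using powers of $z$, we see that every coset of $N$ has an element within a fixed distance of any given height. So $\Gamma$ acts properly discontinuously on triples in $Y$, and it acts cocompactly by Lemma~\ref{lem:inherit}. By Theorem~\ref{thm:bow}, $\Gamma$ is a hyperbolic group with boundary $Y$.

Collapse the closure of each component of $S^1\setminus Y$ to a point. Since $Y$ is perfect, the result is a circle. It is an equivariant quotient of $Y$, on which $\Gamma$ acts faithfully and minimally as a convergence group. By Theorem~\ref{thm:conv}, $\Gamma$ becomes a finitely generated discrete subgroup of $\Isom(\HH^2)$ with full limit set, and so has finite coarea.

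An element of $\Gamma$ of infinite order has exactly two fixed points in $Y$, and it is parabolic precisely when these have been identified. For a boundary leaf $\alpha$, the image of $S_\alpha$ in $\Gamma$ contains an element of infinite order, because $N$ is virtually cyclic. So the parabolic points correspond exactly to the boundary leaves. Remove from $\HH^2$ an invariant family of open horoballs at these points, with disjoint closures. The group $\Gamma$ acts properly and cocompactly on what remains, and by the properties of $N$ above the action of $H$ is $\phi$-geometric. The horocycles are the lines $\partial_\alpha$.
\end{proof}

We next show that a piece which is not periodic is stretched by an unbounded amount. A \emph{box} $Q=(x,y,z,w)$ is a quadruple of distinct points of $Y$ in cyclic order, in either direction. It determines disjoint closed arcs $I=[x,y]$ and $J=[z,w]$ of $S^1$. We write $[Q]$ for its cross-ratio, which lies in $(0,1)$. Boxes \emph{converge} to a geodesic $\{a,b\}$ if their two arcs shrink to $a$ and $b$. Let
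\[
\cB_\delta=\{hQ: h\in H\text{ and } Q \text{ is a $\delta$-separated box}\}.
\]

\begin{lemma}\label{lem:unbounded}
If $\Omega$ is not periodic, then for some $\delta>0$ there are $Q_n\in\cB_\delta$ with $[Q_n]\to0$.
\end{lemma}

\begin{proof}
Suppose that there are no such boxes. Then no sequence in $H$ can take uniformly separated quadruples of $Y$ to quadruples in which exactly two points merge in the limit. Fix distinct $a_1,\dots,a_5\in Y$. By Lemma~\ref{lem:inherit} there are $h_n\in H$ with $\phi(h_n)\to\infty$ and $h_n(a_1,a_2,a_3)$ uniformly separated. We may then assume that the five sequences $h_na_i$ have distinct limits.

We claim that $\{h_n\}$ and $\{h_n^{-1}\}$ are equicontinuous on $Y$. Otherwise there are $x_n,y_n\in Y$ such that one of the pairs $(x_n,y_n)$ and $(h_nx_n,h_ny_n)$ converges to a single point, and the other to two distinct points. For at least two indices $i,j$, the points $a_i,a_j$ differ from the limits of the first pair and the points $\lim h_na_i,\lim h_na_j$ differ from the limits of the second. The quadruples $(x_n,y_n,a_i,a_j)$ and their images then contradict our supposition.

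By the Arzel\`a--Ascoli theorem, after passing to a sparse subsequence, the elements $g_n=h_n^{-1}h_{n+1}$ have nonzero height and converge uniformly to the identity on $Y$. For fixed $h\in H$, the commutators $[g_n,h]$ also converge to the identity on $Y$, and they lie in $X_D$. By (G1) they take finitely many values, so they eventually act trivially on $Y$. As $H$ is finitely generated, some $g=g_n$ commutes on $Y$ with all of $H$.

Let $y\in Y$, and take $y',y_k\in Y\setminus\{y\}$ with $y_k\to y$. Choose $v_k\in H$ of bounded height such that $v_k^{-1}(y,y_k,y')$ converges to a distinct triple $(p,q,r)$. Applying \eqref{eq:zoom} to $v_k^{-1}$ and $[y,y_k,y',v_kx]$ shows that $v_kx\to y$ for each $x\neq r$. Choose $x\in Y$ with $x\neq r\neq gx$. Then $gy=\lim gv_kx=\lim v_kgx=y$. So $g$ acts trivially on $Y$, and $\Omega$ is periodic.
\end{proof}

\section{Invariant laminations}\label{sec:lam}

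In this section and the next, $\Omega$ is not periodic.

\subsection{Counting crossings}
A box or a geodesic \emph{crosses} a box with arcs $I,J$ if its two arcs, or its two endpoints, lie in different components of $S^1\setminus(I\cup J)$. If two sequences of boxes converge to crossing geodesics, then their terms eventually cross.

\begin{lemma}\label{lem:count}
Fix $\delta,C>0$ and a closed geodesic $\alpha$. There is $N$ such that, for every $Q\in\cB_\delta$, at most $N$ elements $k\in H\cap X_C$ have $kQ$ crossing $Q$, and at most $N$ translates of $\alpha$ cross $Q$. The first bound depends only on $\delta$ and $C$.
\end{lemma}

\begin{proof}
Since $X_C$ is invariant under conjugation, we may assume that $Q$ is itself $\delta$-separated. Points in different components of $S^1\setminus(I\cup J)$ are then at least $\delta$ apart, which proves the claim about $\alpha$. Suppose that $kQ=(x',y',z',w')$ crosses $Q$. Its two arcs are at least $\delta$ apart, and Proposition~\ref{prop:circle}(1), applied to $k^{-1}$, bounds $[kQ]$ from below. This bounds $|x'-y'|$ from below. So $k$ takes a $\delta$-separated triple to a uniformly separated triple, and (G1) applies.
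\end{proof}

\begin{lemma}\label{lem:flat}
No sequence in $\cB_\delta$ converges to a boundary leaf of $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $Q_n=h_nQ_n'$ converges to the boundary leaf $\alpha=\{a,b\}$, where $h_n\in H$ and $Q_n'$ is $\delta$-separated. Let $A$ be the open arc from $a$ to $b$ whose closure contains $Y$. We may label $Q_n$ so that $a\leq x_n<y_n<z_n<w_n\leq b$ along $\overline A$, with $y_n\to a$ and $z_n\to b$. By Lemma~\ref{lem:Z2}(1) there are $v_n\in S_\alpha$ such that $v_n^{-1}h_n$ has bounded height and $v_n^{-1}y_n\to y\in A$.

Let $s\in S_\alpha$ move every point of $A$ towards $b$. For each fixed $j$ we have $s^jy_n<z_n$ for large $n$. Since $S_\alpha$ acts on $A$ through an abelian group, this gives $s^jv_n^{-1}y_n<v_n^{-1}z_n$. As $s^jy\to b$, we conclude that $v_n^{-1}z_n\to b$. So the second arc of $v_n^{-1}Q_n$ shrinks to $b$ while the first stays away from $b$, and $[v_n^{-1}h_nQ'_n]\to0$. This contradicts Proposition~\ref{prop:circle}(1).
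\end{proof}

\subsection{The first lamination}

\begin{definition}
A nonempty $H$-invariant lamination $\Lambda$ with leaves in $\Omega$ is \emph{essential} if it has no proper nonempty closed invariant subset, contains no closed geodesic, and is crossed by no closed geodesic.
\end{definition}

By Lemma~\ref{lem:inherit}, a fixed compact set of geodesics meets the $H$-orbit of each geodesic in $\Omega$. So every nonempty closed invariant set of such geodesics contains a minimal one.

\begin{proposition}\label{prop:first}
There is an essential lamination.
\end{proposition}

\begin{proof}
Take $Q_n=(x_n,y_n,z_n,w_n)\in\cB_\delta$ as in Lemma~\ref{lem:unbounded}. Put $\xi_n(p)=\log(|p-x_n|/|p-z_n|)$. This maps each open arc between $x_n$ and $z_n$ onto $\R$. By Ptolemy's identity,
\[
\xi_n(w_n)-\xi_n(y_n)=\log\frac{1-[Q_n]}{[Q_n]}\to\infty.
\]
Enumerate the closed geodesics, if any, as $\alpha_1,\alpha_2,\dots$. Let $E_{n,j}$ consist of the points $kx_n$ for which $k\in H\cap X_j$ and $kQ_n$ crosses $Q_n$, together with the endpoints of those translates of $\alpha_1,\dots,\alpha_j$ that cross $Q_n$. By Lemma~\ref{lem:count}, the size of $E_{n,j}$ is bounded independently of $n$. So if $j_n\to\infty$ slowly enough, there are points $e_n\in S^1$ such that $\xi_n(e_n)$ lies between $\xi_n(y_n)$ and $\xi_n(w_n)$, at a distance tending to infinity from both and from $\xi_n(E_{n,j_n})$.

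Choose $v_n\in H$ of bounded height such that $v_n(x_n,z_n,e_n)$ converges to a distinct triple $(x,z,e)$, and let $\ell=\{x,z\}$. We have $[p,x_n,z_n,e_n]=\exp(\xi_n(p)-\xi_n(e_n))$. By \eqref{eq:zoom}, if $\xi_n(p_n)-\xi_n(e_n)\to-\infty$ then $v_np_n\to x$, and likewise if this difference tends to $+\infty$ then $v_np_n\to z$. Hence $v_nQ_n\to\ell$, and the sets $v_nE_{n,j_n}$ accumulate only at $x$ and $z$.

Suppose that $h\ell$ crosses $\ell$ for some $h\in H$. The elements $k_n=v_n^{-1}hv_n$ have height $\phi(h)$, and $k_nQ_n$ crosses $Q_n$ for large $n$. So $k_nx_n\in E_{n,j_n}$. But $v_nk_nx_n\to hx\notin\{x,z\}$, a contradiction. Similarly, if a closed geodesic $\alpha$ crossed $\ell$, the endpoints of $v_n^{-1}\alpha$ would lie in $E_{n,j_n}$ for large $n$, which is impossible.

Thus the closure of $H\ell$ is a lamination crossed by no closed geodesic. A closed geodesic in it would belong to $\Sigma$, and so be a boundary leaf. Every leaf is a limit of boxes in $\cB_\delta$, so Lemma~\ref{lem:flat} rules this out. Any minimal sublamination is therefore essential.
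\end{proof}

\subsection{Gaps}
Let $\Lambda$ be essential. It has no isolated leaf, since otherwise minimality would make it discrete and its leaves would be closed geodesics. By Lemma~\ref{lem:asymp}, no leaf shares an endpoint with a closed geodesic, or with a leaf of a different essential lamination.

The set $G\Lambda\cup\Sigma$ is a $G$-invariant lamination, and by the \emph{gaps of $\Lambda$} we mean its gaps inside $\Omega$. A gap is a \emph{crown} on the boundary leaf $\alpha$ if its vertices are the two endpoints of $\alpha$ together with a bi-infinite sequence converging to them, consecutive terms being joined by leaves of $\Lambda$.

\begin{lemma}\label{lem:gaps}
The lamination $\Lambda$ has a gap. Each gap is a finite ideal polygon with sides in $\Lambda$, or a crown, and there is one crown on each boundary leaf. The only closed geodesics in $\Omega$ are its boundary leaves.
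\end{lemma}

\begin{proof}
A boundary leaf does not belong to the closed set $\Lambda$, so it is a side of a gap. If there are no gaps, then $H=G$ and $\Lambda$ covers $\HH^2$. In that case, of any three leaves one separates the other two. Indeed, otherwise consider the last leaf that weakly separates the first from both of the others; the leaves just beyond it would do so too. The leaves are therefore linearly ordered. At each end of this order they shrink to a point of $S^1$, as a limit geodesic would be a leaf with further leaves beyond it. This gives a finite orbit, contrary to Proposition~\ref{prop:circle}(3).

Let $\Delta$ be a gap with vertex set $F$. If $F$ is finite, then each side shares an endpoint with another, so none is a closed geodesic. Suppose that $F$ is infinite. Lemma~\ref{lem:derived} applies to $F$. Some side of $\Delta$ lies in $\Lambda$, and its endpoints lie in the closure of a component $A$ of $S^1\setminus F'$. The corresponding side $\alpha$ of $F'$ is a closed geodesic, so these endpoints lie in $A$ itself.

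Suppose that a closed geodesic $\beta$ crosses $\alpha$. It crosses no side of $\Delta$, so it lies in $\Delta$, and its endpoint in $A$ is an isolated point of $F$. Then $\beta$ shares an endpoint with two sides of $\Delta$, which is impossible. Hence $\alpha\in\Sigma$, so $\alpha$ is a boundary leaf. As $A$ meets $Y$, we get $Y\subset\overline A$. Therefore $F'$ consists of the endpoints of $\alpha$, and $\Delta$ is a crown on $\alpha$.

Finally, a closed geodesic in $\Omega$ lies in a gap and shares no endpoint with a leaf of $\Lambda$. So it is the boundary leaf of a crown.
\end{proof}

\begin{lemma}\label{lem:fan}
If $\sigma\in\Lambda$ is a side of a gap, then it is a limit of leaves that share no endpoint with it.
\end{lemma}

\begin{proof}
Write $\sigma=\{a,b\}$. It is a limit of other leaves, all on the side away from the gap. Suppose that one of the leaves on that side ends at $a$. As leaves do not cross, $\sigma$ then has an open neighbourhood $W\subset\Lambda$ all of whose members end at $a$.

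Let $\sigma'$ be the other side of the gap at $b$. By Lemma~\ref{lem:asymp} and minimality, some $v\in H$ takes both $\sigma$ and $\sigma'$ into $W$. This forces $vb=a$. So the members of the neighbourhood $v^{-1}W$ of $\sigma$ all end at $b$, and $W\cap v^{-1}W=\{\sigma\}$. This is impossible, as $\sigma$ is not isolated. The same argument applies to $b$.
\end{proof}

\begin{lemma}\label{lem:dynamics}
Let $\Delta$ be a gap of $\Lambda$. Some $g\in H$ of nonzero height fixes every vertex of $\Delta$ and has the following property. Let $\sigma=\{a,b\}\in\Lambda$ be a side of $\Delta$, cutting off the open arc $A$. Then there are a sign $\epsilon$ and fixed points $a^*,b^*\in A\cap Y$ of $g$ such that $g^\epsilon$ moves each point of the subarc $(a,a^*)$ of $A$ towards $a$, and each point of $(b^*,b)$ towards $b$. Both subarcs contain infinitely many points of $Y$.
\end{lemma}

\begin{proof}
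A triple of consecutive vertices of $\Delta$ has only finitely many $\delta$-separated translates for each $\delta$. By Lemma~\ref{lem:inherit}, it is fixed by some $g$ of nonzero height. This element preserves $\Omega$, $\Delta$ and the orientation of $S^1$, so it fixes all vertices of $\Delta$.

Let $F=\Fix(g)\cap Y$, so that $uF=\Fix(ugu^{-1})\cap uY$. If $uF$ contains a $\delta$-separated triple, there are finitely many possibilities for $uY$. By (G1) there are also finitely many for $ugu^{-1}$, whose height is $\phi(g)$. So if $F$ is infinite, Lemmata~\ref{lem:derived} and~\ref{lem:gaps} show that all sides of $F'$ are boundary leaves. We have $F'\neq Y$, because $\Omega$ is not periodic. Considering a component of $S^1\setminus F'$ that meets $Y$, we see that $F'$ is the pair of endpoints of a boundary leaf. Whether or not $F$ is infinite, $a$ and $b$ are therefore isolated in $F$.

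Let $a^*$ be the first point of $F$ after $a$ along $\overline A$, and let $b^*$ be the last before $b$. By Lemma~\ref{lem:fan}, the arcs $(a,a^*)$ and $(b^*,b)$ contain infinitely many points of $Y$. They contain no fixed point of $g$, since if $g$ fixes a point in a component of $S^1\setminus Y$ then it fixes the ends of that component. Let $\lambda$ be a leaf very close to $\sigma$ with both endpoints in $A$. As $g\lambda$ does not cross $\lambda$, one of $g^{\pm1}$ moves both endpoints of $\lambda$ towards the corresponding endpoints of $\sigma$. This gives $\epsilon$. It also shows that $a^*\neq b$ and $b^*\neq a$.
\end{proof}

\subsection{The second lamination}

\begin{proposition}\label{prop:second}
There are two distinct essential laminations.
\end{proposition}

\begin{proof}
Let $\Lambda$ be essential, and apply Lemma~\ref{lem:dynamics} to one of its gaps. This gap has at least three sides in $\Lambda$, so two of them, $\sigma_1$ and $\sigma_2$, have the same sign $\epsilon$. Put $k=g^{-\epsilon}$ and $m=\{a_1^*,a_2^*\}$, where $a_i$ and $a_i^*$ are the points associated to $\sigma_i$. The geodesic $m$ is fixed by $k$ and crosses $\sigma_1$. If $Q$ is a box with one arc in $(a_1,a_1^*)$ and the other in $(a_2,a_2^*)$, then $k^nQ\to m$. These boxes all lie in one set $\cB_\delta$.

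Since $k$ fixes $m$, every $H$-translate of $m$ has the form $hm$ with $|\phi(h)|\leq|\phi(k)|+D$. If $h_1m,\dots,h_rm$ are distinct translates of this form that cross $m$, then for large $n$ all of the boxes $h_ik^nQ$ cross $k^nQ$. Lemma~\ref{lem:count} bounds $r$. So only finitely many $H$-translates of $m$ cross $m$.

Let $\Lambda'$ be the set of accumulation points of $Hm$. It is nonempty, since $m$ crosses $\Lambda$ and so is not a closed geodesic. By the previous paragraph, no member of $\Lambda'$ crosses a member of $Hm$. Hence $\Lambda'$ is a lamination, and $\sigma_1\notin\Lambda'$. Its leaves are limits of boxes in $\cB_\delta$, so none is a boundary leaf, by Lemma~\ref{lem:flat}. There are no other closed geodesics in $\Omega$, by Lemma~\ref{lem:gaps}, and each closed geodesic lies in some piece. So a minimal sublamination of $\Lambda'$ is essential and differs from $\Lambda$.
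\end{proof}

Theorem~\ref{thm:C} now follows from Lemmata~\ref{lem:Z2} and~\ref{lem:gaps} and Propositions~\ref{prop:sigma} and~\ref{prop:second}.

\section{Constructing a surface from two laminations}\label{sec:plane}

Fix distinct essential laminations $\Lambda^+$ and $\Lambda^-$, and recall that they have no endpoint in common. This section proves the following.

\begin{proposition}\label{prop:model}
A piece that is not periodic has a model.
\end{proposition}

\subsection{The interior}
The \emph{classes} of $\Lambda^\pm$ are its gaps, together with those leaves that are not sides of gaps. As no leaf is isolated, the classes of either lamination partition $\Omega$. Two points lie in the same class exactly when no leaf separates them. A \emph{cell} is a nonempty intersection of a class of $\Lambda^+$ with a class of $\Lambda^-$. Cells are closed and convex, and lying in the same cell is a closed equivalence relation on $\Omega$.

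If a cell is not compact, its two classes share an ideal point. They must then be the two crowns on a boundary leaf $\alpha$, and we denote their intersection by $E_\alpha$. The only ideal points of $E_\alpha$ are the endpoints of $\alpha$. So its boundary consists of $\alpha$ and a bi-infinite polygonal line with compact edges $e_i$, for $i\in\Z$. Each edge has the form $e_i=\sigma_i\cap E_\alpha$ for a side $\sigma_i$ of one of the crowns. The $\sigma_i$ are distinct, they belong alternately to $\Lambda^+$ and $\Lambda^-$, and $\sigma_i$ crosses $\sigma_{i+1}$.

\begin{lemma}\label{lem:cells}
A compact subset of $\Omega$ meets only finitely many $E_\alpha$, and the union of the compact cells that meet it is bounded.
\end{lemma}

\begin{proof}
Otherwise there are distinct cells containing segments $[x_n,y_n]$ that converge to a ray. This ray lies in a cell, which must be some $E_\alpha$. For large $n$ the points $x_n$ lie outside $E_\alpha$, so we may assume that they lie beyond a single leaf $\sigma_i$. The segments then lie beyond $\sigma_i$ too. So the ray is contained in the compact set $e_i$, a contradiction.
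\end{proof}

The set $U=\Omega\setminus\bigcup_\alpha E_\alpha$ is thus the complement in $\HH^2$ of a locally finite family of disjoint closed topological half-planes, and so is a plane. The compact cells decompose it upper semicontinuously. By Theorem~\ref{thm:moore}, the space $P$ of compact cells is a plane.

Let $\cX\subset\Lambda^+\times\Lambda^-$ be the space of crossing pairs of leaves, on which $H$ acts. Taking the point of intersection identifies $\cX$ with a closed subset of $\HH^2$. Each compact cell meets $\cX$, for instance in any of its extreme points, so $\cX\cap U\to P$ is a proper surjection. The group $H$ permutes the classes of each lamination, so it preserves $\cX\cap U$ and its partition into cells. It therefore acts on $P$ by homeomorphisms.

\subsection{The boundary}
Let $\sigma\in\Lambda^\pm$ be a side of a crown. Take a short geodesic segment that leaves $\sigma$ transversally, away from the crown. The classes of $\Lambda^\pm$ meet it in points and closed intervals. Collapsing these gives an arc whose points are classes, ordered by separation, and whose initial point is the crown. The germ of this arc at its initial point does not depend on the segment, and $H$ permutes the germs obtained from the various $\sigma$.

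A subgroup of index at most two in $H_\sigma$ fixes all vertices of the crown. By (G1) and Lemma~\ref{lem:dynamics}, $H_\sigma$ is therefore virtually cyclic, and $\phi$ maps it onto an infinite cyclic group with finite kernel. This kernel acts trivially on the germ. By Lemma~\ref{lem:dynamics}, a generator of the quotient has no fixed point near the initial point, other than that point. So there is a coordinate $x_\sigma\in[0,\varepsilon)$ on the germ in which the generator or its inverse is $x\mapsto x/(1+x)$. Make such a choice for one side in each $H$-orbit, and transport it to the others. Every $h\in H$ then maps the germ at $\sigma$ to the germ at $h\sigma$ by a formula
\begin{equation}\label{eq:germ}
x\mapsto \frac{x}{1+jx},\qquad j\in\Z.
\end{equation}

Fix $\alpha$ and write $x_i=x_{\sigma_i}$. Since $\sigma_i$ crosses $\sigma_{i+1}$, a class with $x_i$ small meets each class with $x_{i+1}$ small. By Lemma~\ref{lem:cells} the intersection is a compact cell, unless both coordinates vanish. For suitably small $\varepsilon_i$, we obtain an injective map
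\[
V_i=\bigl([0,\varepsilon_i)\times[0,\varepsilon_{i+1})\bigr)\setminus\{(0,0)\}\to P,
\]
which is continuous by upper semicontinuity. A cell of $V_i$ with $x_i>0$ lies beyond $\sigma_i$, and a class other than the crown lies beyond exactly one side of the crown. It follows that $V_{i-1}$ and $V_i$ meet exactly in the axis on which only $x_i$ is nonzero, and that nonconsecutive sectors $V_i$ are disjoint. By invariance of domain, the sectors glued along these axes form an open subset of $P$. We also note two facts. The cells of $V_i$ whose coordinates tend to zero accumulate only on $e_i\cup e_{i+1}$. Conversely, a point of $U$ sufficiently close to a given point of $e_i$ lies in a cell of $V_{i-1}\cup V_i$ with small coordinates.

Now blow up the missing origin of each $V_i$ in polar coordinates, adding a quarter circle of directions. These quarter circles join end to end to form a line $\partial_\alpha$, which we metrise by angle. Doing this for every $\alpha$ gives a surface $\widehat P$ with interior $P$ and boundary $\bigsqcup_\alpha\partial_\alpha$. It is Hausdorff by the first of the two facts. The maps \eqref{eq:germ} are smooth with derivative $1$ at $0$, so the action of $H$ extends to $\widehat P$ and preserves the metrics on the boundary. The group $S_\alpha$ preserves the direction of $\partial_\alpha$, so it acts by translations. Finally, the two facts and Lemma~\ref{lem:cells} show that
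\begin{equation}\label{eq:compact}
\begin{gathered}
\text{a subset of $P$ is relatively compact in $\widehat P$ if and only if}\\
\text{all of its cells meet one compact subset of $\HH^2$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
It remains to show that the action on $\widehat P$ is $\phi$-geometric. Let $L\subset\widehat P$ be open and relatively compact. If $hL$ meets $L$, then it does so at a point of $P$. By \eqref{eq:compact} and Lemma~\ref{lem:cells}, $h$ then takes a crossing pair in a fixed compact subset of $\cX$ to another pair in that subset. The four endpoints of these pairs are uniformly separated, so (G1) follows from Proposition~\ref{prop:circle}(2).

Given $p\in P$ and $t\in\R$, choose a crossing pair $(\lambda^+,\lambda^-)$ in the cell $p$. Apply Lemma~\ref{lem:inherit} to the endpoints of $\lambda^+$ and one endpoint of $\lambda^-$. We obtain $v\in H$ with $|\phi(v)-t|\leq C$ that makes this triple $\delta$-separated. As the two leaves cross, both $v^{-1}\lambda^+$ and $v^{-1}\lambda^-$ have $\delta$-separated endpoints. The set of crossing pairs with this property is compact, because $\Lambda^+$ and $\Lambda^-$ share no endpoint. By \eqref{eq:compact}, $v^{-1}p$ lies in a fixed compact subset of $\widehat P$. This is (G2) for points of $P$. For a boundary point, approximate it by points of $P$. By (G1), the corresponding elements $v$ take only finitely many values, and one of them works in the limit.
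\end{proof}

\section{Constructing the $3$-manifold}\label{sec:final}

We first glue the models together. The two models adjacent to a leaf of $\Sigma$ may induce different actions on the corresponding boundary lines, as happens for a Dehn twist, so we interpolate between them.

\begin{theorem}\label{thm:plane}
Under the hypotheses of Theorem~\ref{thm:B}, $G$ has a $\phi$-geometric action on $\R^2$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:periodic} and~\ref{prop:model}, every piece has a model. Choose one for a piece in each orbit, and induce to obtain an action of $G$ on a disjoint union of models, one for each piece.

Let $\alpha\in\Sigma$, and let $\partial_0,\partial_1$ be the corresponding boundary lines in the two adjacent models. By Lemma~\ref{lem:Z2}, $W=S_\alpha^{\mathrm{ab}}\otimes\R$ has dimension two, and $\phi$ defines a nonzero functional on it. Let $V$ be the kernel of this functional. The action of $S_\alpha$ on $\partial_i$ gives a linear map $\psi_i$ from $W$ to the space of translations of $\partial_i$. This map is not a multiple of $\phi$, by (G1), since large slabs in $S_\alpha$ are infinite. So it is an isomorphism on $V$, and we use it to regard $\partial_i$ as an affine line over $V$. Then $\psi_i$ becomes a projection $W\to V$.

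Let $B_\alpha$ be the quotient of $\partial_0\times\partial_1\times[0,1]$ by the relation
\[
(y_0,y_1,r)\sim(y_0+v_0,\,y_1+v_1,\,r)\quad\text{whenever } v_0,v_1\in V\text{ and } (1-r)v_0+rv_1=0.
\]
This is a strip with boundary $\partial_0\sqcup\partial_1$. The construction involves no choices, so $G$ acts on the disjoint union of the strips, with $r$ replaced by $1-r$ when the two sides are exchanged. Base points in $\partial_0$ and $\partial_1$ identify $B_\alpha$ with $V\times[0,1]$, in such a way that $s\in S_\alpha$ acts by
\[
(v,r)\mapsto(v+\psi_r(s),r),\qquad \psi_r=(1-r)\psi_0+r\psi_1.
\]
Each $\psi_r$ is the identity on $V$, so $(\psi_r,\phi)\colon W\to V\times\R$ is an isomorphism for all $r\in[0,1]$. It follows that $S_\alpha$, and hence $G_\alpha$, acts $\phi$-geometrically on $B_\alpha$.

Glue the strips to the models. They are simply connected and are joined in the pattern of the tree dual to $\Sigma$. So the result is a simply connected noncompact surface without boundary, that is, a plane. The models and strips form a locally finite closed cover of it, with finitely many orbits, and each is acted on $\phi$-geometrically by its stabiliser. This gives (G2) for $G$. A compact set meets finitely many members of the cover, and the elements taking one member to another form a coset of a stabiliser, so (G1) holds as well.
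\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Proposition~\ref{prop:susp} to the action from Theorem~\ref{thm:plane}.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $G$ be a $\PD^3$ group and suppose that $\qker(\phi)$ is coarsely connected.

Assume first that $\phi$ is not a homomorphism. Then $G$ is not amenable, so it is not the group of a torus or Klein-bottle bundle. By Theorem~\ref{thm:HT} the quasikernel is coarsely equivalent to $\HH^2$, and by Subsection~\ref{sub:qm} so are all large slabs. Theorem~\ref{thm:B} gives a properly discontinuous cocompact action on $\R^3$, which is free because $G$ is torsion-free. The quotient $M$ is a closed aspherical $3$-manifold with fundamental group $G$, and the translation flow descends to the required flow on $M$.

The case of a homomorphism is classical. Its kernel is finitely generated and its image is free abelian, so $G$ maps onto $\Z$ with finitely generated kernel. As recalled in the introduction, $G=\pi_1(M)$ for a closed aspherical surface bundle $M$. By Bieri--Neumann--Strebel \cite[Theorems B1 and E]{BNS}, a nonzero class in $H^1(M;\R)$ with finitely generated kernel is represented by a nowhere-vanishing closed $1$-form $\omega$. Take the flow of a vector field on which $\omega$ equals $1$.

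For the converse we smooth $\bar\phi$ along the flow, following the idea of \cite[Section 2]{CZ}. Let $\Phi$ be the lifted flow, take $K$ as in Definition~\ref{def:adapted}, and fix $T>K^2$. The continuous function
\[
f(x)=\frac1T\int_0^T\bar\phi(\Phi_tx)\,dt
\]
differs from $\bar\phi$ by a bounded amount, and its derivative along flow lines is at least $1/K-K/T>0$. So $f^{-1}(0)$ meets each flow line exactly once and is a retract of $\widetilde M$. In particular it is connected. Fix $x_0\in\widetilde M$. Each point of $f^{-1}(0)$ is uniformly close to a point $gx_0$ with $g$ of bounded height. In the other direction, for $g$ in a given slab, $gx_0$ reaches $f^{-1}(0)$ after flowing for a bounded time. Large slabs are therefore coarsely connected. Since $D>0$, the quasikernel is at finite Hausdorff distance from them, so it is coarsely connected too.
\end{proof}

\end{document}
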